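\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,mathtools}
\usepackage{fullpage}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cF{\mathcal{F}}
\def\fB{\mathfrak{B}}
\def\fX{\mathfrak{X}}
\def\A{\mathsf{A}}
\def\ovl#1{\overline{#1}}
\def\gp{\mathrm{gp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\cone}{cone}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\title{Polystable morphisms and log alterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct a polystable reduction of proper, log smooth and saturated morphisms which commutes with arbitrary base change. This solves a problem of Abramovich, Temkin and W\l odarczyk. We also show that a log smooth morphism of Zariski log regular schemes has a semistable reduction which changes nothing over the locus where the morphism is already semistable, and that no construction has both properties.
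\end{abstract}

\maketitle

\section{Introduction}
Our main result is a functorial form of semistable reduction, over a base of any dimension and any characteristic.

\begin{thm}\label{thm-main}
To every proper, log smooth and saturated morphism $f\colon X\to B$ of fs log schemes one can attach a log alteration $B'\to B$ and a log modification $X'\to X\times_BB'$ such that $X'\to B'$ is polystable and the following hold.
\begin{itemize}
\item[(a)] For every morphism $T\to B$ of fs log schemes, the pair attached to $X\times_BT\to T$ is $(B'\times_BT,\,X'\times_BT)$.
\item[(b)] If $Y\to B$ is a second such morphism and $Y\to X$ is a strict surjective $B$-morphism, the pair attached to $Y\to B$ is $(B',\,X'\times_XY)$.
\item[(c)] If $f$ is strict, then $B'=B$ and $X'=X$.
\end{itemize}
\end{thm}

A {\em log modification} subdivides the cones of a log structure. A {\em log alteration} may also extract roots, and is then a stack; see Section \ref{sec-log}. A log smooth morphism is {\em polystable} if it is locally smooth over a scheme with equations
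$$
x_{i0}\,x_{i1}\cdots x_{ik_i}=m_i\qquad(i=1,\ldots,r),
$$
where the $m_i$ are sections of the log structure of the base, and the log structure is generated over that of the base by the $x_{ij}$ and some further coordinates. It is {\em semistable} if moreover the stalks of $\ovl{\M}$ on the base are free and the $m_i$ are distinct members of the basis. By (a) and (b), the construction respects all automorphisms. It extends by descent to the case where $B$ is an algebraic stack, quasi-compact or not.

Our second result concerns the locus where nothing needs to be done.

\begin{thm}\label{thm-strong}
Let $f\colon X\to B$ be a log smooth morphism of finite type between noetherian log regular schemes with Zariski log structures. Let $U\subset B$ be an open subset over which $f$ is semistable. Then there are a projective log alteration $B'\to B$ and a projective log modification $X'\to X\times_BB'$, both isomorphisms over $U$, such that $X'\to B'$ is semistable.
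\end{thm}

These theorems continue a line of results on improving a morphism by combinatorial changes of the base. F.~Kato \cite{FK} showed that a quasi-compact morphism of fs log schemes becomes integral after a log blow-up, \'etale locally on the base. By Tsuji \cite{Ts}, it then becomes saturated after extracting roots. For proper log smooth morphisms of toroidal embeddings, Molcho \cite{Mol} made these two steps global and universal.

The remaining step, from saturated to semistable, is due to \cite{KKMS} over a curve. In general it was conjectured by Abramovich and Karu \cite[8.4]{AK} and proved by Adiprasito, Liu and Temkin \cite[2.7]{ALT}, after the polystable reduction over valuation rings of height one in \cite{ALPT}. The construction of \cite{ALT} repeatedly dilates and subdivides the whole base. It therefore changes the semistable locus, and it is only shown to be compatible with surjective local isomorphisms. Polystability, unlike semistability, survives base change, and Abramovich, Temkin and W\l odarczyk \cite[\S1.2]{ATW} asked for a functor giving polystable reduction, necessarily with a stack as base. Theorem \ref{thm-main} provides one.

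Both theorems come from one polyhedral statement: a semistable reduction over a subcomplex of the base always extends to the whole base (Theorem \ref{thm-ext}). Its proof does not use the theorem of \cite{ALT}, so it also gives a short proof of the polyhedral conjecture of Abramovich and Karu. Lowering multiplicities by box points goes back to Knudsen, Mumford and Waterman \cite{KKMS}, and the triangulations of Lemma \ref{lem-dice} follow \cite{HPPS} and \cite[3.7]{ALT}. The new point is that a star subdivision at a box point can be treated as a base change along the shear $(b,t)\mapsto b-tc$. This confines every step to the part of the base over which there is a singularity. We obtain functoriality by applying the extension theorem, one finite piece at a time, to a universal family of polyhedra parametrized by their edge lengths.

We record two consequences. Let $f\colon X\to B$ be a proper, surjective, log smooth morphism of toroidal embeddings. By \cite{Mol} there is a universal log alteration of $B$ over which $f$ becomes saturated, and its formation commutes with morphisms of toroidal embeddings $T\to B$ (see \cite[\S1.2]{ATW}). Applying Theorem \ref{thm-main} over that stack gives:

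\begin{cor}\label{cor-toroidal}
Proper, surjective, log smooth morphisms of toroidal embeddings have a polystable reduction which commutes with base change by every morphism of toroidal embeddings.
\end{cor}

The second consequence, proved in Section \ref{sec-proof}, makes semistable reduction local on the base.

\begin{cor}\label{cor-local}
To every morphism as in Theorem {\rm\ref{thm-main}} one can attach a log alteration $B''\to B$ and a log modification $X''\to X\times_BB''$ such that $X''\to B''$ is semistable, property {\rm(a)} holds for all strict $T\to B$, and property {\rm(b)} holds.
\end{cor}

\begin{rem}
The two theorems cannot be merged. No reduction that respects automorphisms is an isomorphism over the semistable locus (Proposition \ref{prop-example}). The rule in Theorem \ref{thm-main} depends on choices made once and for all; it is proper, but we do not assert that it is projective. Log smoothness is assumed throughout. In characteristic zero it can be arranged by \cite{ATW}, at the cost of a modification of the base which our theorems do not control.
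\end{rem}

Section \ref{sec-cones} collects what we need on cone complexes. Section \ref{sec-ext} proves the extension theorem, and Section \ref{sec-univ} constructs the universal family. Section \ref{sec-log} passes from cones to log schemes, and Section \ref{sec-proof} completes the proofs.

\subsection{Notation and conventions}
Fiber products of log schemes are taken in the fs category. For an fs monoid $P$ we write $\A_P=\Spec\Z[P]$, with its usual log structure. The relative interior of a convex set $K$ is $K^\circ$.

\section{Cone complexes}\label{sec-cones}
A {\em cone} is a strictly convex rational polyhedral cone $\sigma$ spanning $N_\sigma\otimes\R$, where $N_\sigma$ is a lattice. Faces carry the induced lattices. The {\em generators} of $\sigma$ are the primitive vectors on its rays, and $L_\sigma\subset N_\sigma$ is the sublattice they span. The cone is {\em regular} if its generators form a basis of $N_\sigma$.

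A {\em complex} is a finite collection of cones glued along faces, such that distinct faces of one cone are never identified. It need not be connected. Maps of complexes are linear and integral on each cone. A fiber product has cones $\sigma\times_\tau\rho$, with the lattices induced from $N_\sigma\times_{N_\tau}N_\rho$. An {\em alteration} is a subdivision followed by a passage to sublattices of finite index, compatible with faces. It is {\em trivial} over a subcomplex if it changes neither cones nor lattices there.

A {\em convex function} on a complex is a continuous function whose restriction to each cone is a maximum of finitely many rational linear forms. Its domains of linearity form a subdivision, and the subdivisions so obtained are called {\em projective}. An alteration is projective if the underlying subdivision is. We use the following standard facts (cf.\ \cite{KKMS}).
\begin{itemize}
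\item[(P1)] Projective subdivisions are stable under composition and base change.
\item[(P2)] Star subdivisions are projective. Star subdividing at all existing rays, in some order, gives a {\em pulling triangulation}. It is simplicial, has no new rays, and leaves simplicial cones unchanged.
\item[(P3)] A projective subdivision of a subcomplex extends to a projective subdivision of the complex, which is simplicial if the given one is.
\end{itemize}
For (P3), treat the remaining cones by increasing dimension. Join an interior vector to the subdivided boundary, and give the convex function a very negative value at that vector.

\begin{dfn}
A map of complexes $f\colon X\to B$ is {\em prepared} if $B$ is regular, $X$ is simplicial, and $f$ sends each generator to a generator or to $0$. It is {\em semistable} if in addition $X$ is regular. A {\em semistable reduction} of a map $f$ is a projective alteration $B'\to B$ together with a projective subdivision $X'\to X\times_BB'$ such that $X'\to B'$ is semistable.

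A map of cones $\sigma\to\tau$ is {\em saturated} if each face $\sigma_0$ of $\sigma$ maps onto a face $\tau_0$ of $\tau$, and $N_{\sigma_0}\to N_{\tau_0}$ is surjective. It is {\em polystable} if it is a base change of a surjective semistable map of cones. A map of complexes is polystable if each cone is polystable over the smallest cone containing its image.
\end{dfn}

Thus a polystable cone over $\tau$ has the form
$$
\Big\{(b,x_{ij},y_l)\ \Big|\ b\in\tau,\ x_{ij}\geq0,\ y_l\geq0,\ \sum\nolimits_jx_{ij}=m_i(b)\Big\}
$$
for integral linear forms $m_i\geq0$ on $\tau$. Its fibers are products of dilated unimodular simplices and an orthant.

\begin{lem}\label{lem-base}
Let $B_0$ be a regular subcomplex of $B$, and let $\phi_1,\ldots,\phi_r$ be convex functions on $B$ which are linear on the cones of $B_0$. Then $B$ has a projective simplicial subdivision, trivial over $B_0$, on whose cones all $\phi_i$ are linear. Any choice of nonzero lattice points on its rays outside $B_0$ turns it into a regular alteration, trivial over $B_0$, with the chosen points as generators.
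\end{lem}

\begin{proof}
Subdivide by $\sum\phi_i$ and take a pulling triangulation. Give each cone the lattice spanned by the chosen points and the generators of $B_0$ that it contains.
\end{proof}

The next lemma triangulates a base change without increasing multiplicities.

\begin{lem}\label{lem-dice}
Let $f\colon Z\to B$ be prepared, and let $g\colon T\to B$ be a map with $T$ regular. Fix total orders on the rays of $Z$ and of $T$. Then $Z\times_BT$ has a projective subdivision $D$ with the following properties.

$(1)$ The subdivision induced on a cone $\sigma\times_\tau\rho$ depends only on the maps $\sigma\to\tau\leftarrow\rho$ and on the orders of the rays of $\sigma$ and $\rho$. It is trivial if $\rho\to\tau$ is an isomorphism.

$(2)$ Let $\sigma'\subset\sigma\times_\tau\rho$ be a cone of a pulling triangulation of $D$. Then $\sigma'$ is spanned by part of a basis of $L_\sigma\times_{N_\tau}N_\rho$. Each of these vectors either maps to a generator of $\rho$, or is $(h,0)$ for a generator $h$ of $\sigma$ with $f(h)=0$.
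\end{lem}

\begin{proof}
Write $e_j$, $v$ and $u$ for the generators of $B$, $Z$ and $T$. Let $b_j$, $x_v$ and $\delta_u$ be the corresponding coordinate functions, extended by zero to the cones that do not contain the generator in question. Then $b_j\circ g=\sum_ua_{uj}\delta_u$ with integers $a_{uj}\geq0$.

For each $j$, list the functions $\delta_u$ in increasing order of $u$, writing $\delta_u$ exactly $a_{uj}$ times. Let $\gamma_{j,p}$ be the sum of the first $p$ entries. Thus $0=\gamma_{j,0}\leq\gamma_{j,1}\leq\cdots$, and the last of these functions is $b_j\circ g$. For a generator $v$ over $e_j$, let $s_v$ be the sum of the $x_{v'}$ over all $v'\leq v$ lying over $e_j$. Define $D$ by the convex function
$$
\sum_j\ \sum_{f(v)=e_j}\ \sum_p\,|s_v-\gamma_{j,p}|.
$$
On a cone $\sigma\times_\tau\rho$, the functions $s_v$ and $\gamma_{j,p}$ restrict, up to repetitions and zeros, to those defined from $\sigma$ and $\rho$ alone. If $\rho=\tau$, each list has one entry and nothing is cut. This proves (1).

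For (2) we may assume $f(\sigma)=\tau$ and $g(\rho^\circ)\subset\tau^\circ$. Consider the functions $\delta_u$, the $x_h$ with $f(h)=0$, and the $s_v$, omitting the last generator $v$ of $\sigma$ over each $e_j$. They form a basis of the dual of $L_\sigma\times_{N_\tau}N_\rho$. In these coordinates $\sigma\times_\tau\rho$ is defined by $\delta_u\geq0$, $x_h\geq0$, and one chain $0\leq s_v\leq s_{v'}\leq\cdots\leq b_j\circ g$ for each $j$.

A maximal cone of $D$ is obtained by placing each $s_v$ between two consecutive $\gamma_{j,p}$. Subtracting the lower of the two from $s_v$ is a unimodular change of coordinates. The cone is then defined by $\delta_u\geq0$, $x_h\geq0$, and chains
$$
0\leq s'\leq s''\leq\cdots\leq\delta_u,
$$
in which each new coordinate occurs exactly once. Its rays are therefore spanned by vectors with entries $0$ and $1$, in which exactly one of the $\delta_u$ and $x_h$ equals $1$. These vectors are as described in (2). Moreover, each defining inequality is given by an integral linear form taking only the values $0$ and $1$ on them. This property passes to faces.

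A pulling triangulation of such a cone joins its first ray to the pulling triangulations of the facets not containing that ray. Each of these facets is cut out by an integral form with value $1$ on the first vector. By induction on the dimension, every simplicial cone obtained is spanned by part of a basis.
\end{proof}

\section{Extension of semistable reductions}\label{sec-ext}

\begin{thm}\label{thm-ext}
Let $f\colon X\to B$ be a map of complexes, and $B_0\subset B$ a subcomplex. Every semistable reduction of $f^{-1}(B_0)\to B_0$ is the restriction of a semistable reduction of $f$.
\end{thm}

In the two lemmas below, $f$ is semistable over $B_0$. An {\em admissible step} is a projective alteration $B'\to B$ together with a projective subdivision $X'\to X\times_BB'$, both trivial over $B_0$. By (P1), a composition of admissible steps is an admissible step.

\begin{lem}\label{lem-prep}
There is an admissible step such that $X'\to B'$ is prepared.
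\end{lem}

\begin{proof}
For $\sigma\in X$, let $Y_\sigma$ be the set of images of its generators. On a cone $\tau\in B$ with generators $e_i$, put
$$
\phi_\sigma(b)=\min\Big\{\sum\lambda_i\ \Big|\ \lambda_i\geq0,\ \ b-\sum\lambda_ie_i\in\cone(Y_\sigma\cap\tau)\Big\}.
$$
If $b$ lies in a face of $\tau$, so do all terms in such a decomposition of $b$. Hence $\phi_\sigma$ is a convex function on $B$. On a cone containing $f(\sigma)$, its zero set is $f(\sigma)$. If $\tau\in B_0$, the nonzero elements of $Y_\sigma\cap\tau$ are generators of $\tau$. Then $\phi_\sigma$ is the sum of the remaining coordinates, and is linear on $\tau$.

Apply Lemma \ref{lem-base} to all $\phi_\sigma$. Each $f(\sigma)$ becomes a union of cones, so each ray of $X\times_BB'$ maps onto a ray or to $0$. On each ray of $B'$ outside $B_0$, choose a generator which lifts to a lattice point of $X$ on every ray above it. Then generators of $X\times_BB'$ map to generators or to $0$. Take a pulling triangulation.
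\end{proof}

For a simplicial cone $\sigma$, put $G_\sigma=N_\sigma/L_\sigma$ and $\mult\sigma=|G_\sigma|$. A {\em box point} of $\sigma$ is a nonzero lattice point whose coordinates with respect to the generators lie in $[0,1)$. The box points of $\sigma$ represent the nonzero elements of $G_\sigma$ bijectively, and those of a face are those of $\sigma$ lying in the face. Call a set of box points of a simplicial complex {\em separated} if no cone contains two of them.

\begin{lem}\label{lem-step}
Suppose that $f$ is prepared and that $B_0$ contains all zero-dimensional cones of $B$. Let $M$ be a separated set of box points of $X$, and let $Z\subset X$ be the subcomplex of cones containing no point of $M$. There is an admissible step with $X'\to B'$ prepared and with the following properties.
\begin{itemize}
\item[(a)] The support of $Z$ is the support of a subcomplex $Z'\subset X'$, and each cone of $X'$ meets it in a face.
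\item[(b)] If $\sigma'\in Z'$ lies in $\sigma\in Z$, the inclusion of lattices induces an injection $G_{\sigma'}\to G_\sigma$.
\item[(c)] If $\sigma'\in X'\setminus Z'$ lies in $\sigma\in X$, then $\mult\sigma'<\mult\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
{\em The base.} Let $\nu\in M$, and put $c=f(\nu)$. The smallest cone containing $\nu$ is not regular, and it maps onto the smallest cone containing $c$. So $c$ lies in no cone of $B_0$; in particular $c\neq0$. On a cone $\tau\in B$ containing $c$, put
$$
t_\nu(b)=\max\{t\mid b-tc\in\tau\}=\min_{j\,:\,b_j(c)>0}\,b_j(b)/b_j(c),
$$
and put $t_\nu=0$ on all other cones. Then $-t_\nu$ is a convex function vanishing on $B_0$. By Lemma \ref{lem-base} there is a regular projective alteration $B'\to B$, trivial over $B_0$, on whose cones all $t_\nu$ are linear and integral. Order the rays of $B'$.

{\em The shear.} Let
$$
T_\nu=\{(b,t)\mid b\in B',\ 0\leq t\leq t_\nu(b)\},
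$$
with the lattices induced from $N_\rho\oplus\Z$ for $\rho\in B'$. Write $t_\nu=\sum_un_u\delta_u$ in the coordinate functions of $B'$. List the $\delta_u$ in order, writing $\delta_u$ exactly $n_u$ times, and let $\gamma_p$ be the sum of the first $p$ entries. Cut $T_\nu$ along the walls $t=\gamma_p$.

On a piece $\gamma_{p-1}\leq t\leq\gamma_p=\gamma_{p-1}+\delta_u$, the functions $t-\gamma_{p-1}$, $\gamma_p-t$ and $\delta_{u'}$ ($u'\neq u$) are integral coordinates identifying the piece with an orthant. So $T_\nu$ becomes a regular complex, and its generators project to generators of $B'$. Glue all the $T_\nu$ along their common subcomplex $B'=\{t=0\}$ to get a regular complex $T$. Define
$$
g\colon T\longrightarrow B,\qquad g(b,t)=b-tf(\nu)\quad\text{on }T_\nu .
$$
Order the rays of $Z$ and $T$, and let $D$ be the subdivision of $Z\times_BT$ given by Lemma \ref{lem-dice}.

{\em The total space.} Let $X^*$ be the star subdivision of $X$ at the points of $M$. These subdivisions do not interact, because $M$ is separated. The cones of $X^*$ are those of $Z$ and the cones $\R_{\geq0}\nu+\sigma_1$, where $\sigma_1\in Z$ is a face of a cone containing $\nu\in M$. Consider the continuous map
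$$
X^*\times_BB'\longrightarrow Z\times_BT,\qquad(t\nu+y,\,b)\longmapsto\big(y,(b,t)\big).\eqno{(\ast)}
$$
It is well defined, since $b-tf(\nu)=f(y)$ forces $t\leq t_\nu(b)$.

Cut $X^*\times_BB'$ along the walls $t=\gamma_p$, for every $\nu$. This subdivision is projective, being defined by the sum of all the functions $|t-\gamma_p|$. The map $(\ast)$ sends each resulting cone linearly and bijectively onto a cone of $Z\times_BT$. Pull back $D$ along $(\ast)$, and let $X'$ be a pulling triangulation of the result. Then $X'\to X\times_BB'$ is projective by (P1) and (P2). Over $B_0$ we have $t=0$ and $g$ is the identity, so the step is admissible by Lemma \ref{lem-dice} (1).

{\em Multiplicities.} Property (a) holds because $Z$ is the locus $t=0$. Let $\sigma'\in X'$ lie in $\sigma\in X$ and over $\rho\in B'$. If $\sigma\in Z$, put $\Lambda=L_\sigma$. Otherwise $\sigma$ contains a unique point $\nu=\sum a_vv$ of $M$. Then $\sigma'$ lies in $\R_{\geq0}\nu+\sigma_1$, where $\sigma_1$ is the facet of $\sigma$ opposite to a generator $v$ with $0<a_v<1$. In this case put $\Lambda=\Z\nu\oplus L_{\sigma_1}$, so that
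$$
[N_\sigma:\Lambda]=a_v\mult\sigma<\mult\sigma.
$$
In both cases $(\ast)$ identifies $\Lambda\cap f^{-1}(N_\rho)$ with the lattice of Lemma \ref{lem-dice} (2). So $\sigma'$ is spanned by part of a basis of $\Lambda\cap f^{-1}(N_\rho)$. Each of these vectors either maps to a generator of $B'$, or is a generator of $X$ mapping to $0$. Hence they are the generators of $\sigma'$, the map $X'\to B'$ is prepared, and $L_{\sigma'}=N_{\sigma'}\cap\Lambda$. Thus $G_{\sigma'}$ embeds in $N_\sigma/\Lambda$, which gives (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm-ext}}]
Add to $B_0$ each zero-dimensional cone that it misses, together with a projective regular subdivision of its preimage \cite[Ch.~I, Theorem 11]{KKMS}.

Let $X_0'\to B_0'$ be the given reduction. By (P3), the subdivision underlying $B_0'$ extends to a projective simplicial subdivision of $B$. Give each cone the lattice spanned by the generators of $B_0'$ and the generators of the other rays that it contains. This is a projective alteration of $B$ extending $B_0'$. Base change $X$ to it, and extend $X_0'$ by (P3).

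We are reduced to the case where $f$ is semistable over $B_0$, and we must make $f$ semistable by admissible steps. By Lemma \ref{lem-prep} we may assume that $f$ is prepared. Let $\mu$ be the largest multiplicity of a cone of $X$. If $\mu=1$ we are done. Otherwise let $k$ be the least number of separated sets $M_1,\ldots,M_k$ such that every cone of multiplicity $\mu$ contains a point of some $M_i$. This number exists, since a single box point is a separated set. We argue by lexicographic induction on $(\mu,k)$.

Apply Lemma \ref{lem-step} to $M_1$. All cones of $X'$ have multiplicity at most $\mu$, and those of multiplicity $\mu$ belong to $Z'$. By (b), each box point of $Z'$ is congruent to a unique box point of $Z$, modulo $L_\sigma$ for any $\sigma\in Z$ containing it. This defines a map $r$ from the box points of $Z'$ to those of $Z$. For $\sigma'\subset\sigma$, the map $r$ sends the box points of $\sigma'$ injectively to those of $\sigma$.

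Put $M_i'=r^{-1}(M_i)$ for $i\geq2$. Two points of $M_i'$ in one cone of $X'$ lie in one cone of $Z'$ by (a), and would give two points of $M_i$ in one cone of $Z$. So $M_i'$ is separated.

Now let $\sigma'\in Z'$ have multiplicity $\mu$ and lie in $\sigma\in Z$. Then $G_{\sigma'}\to G_\sigma$ is bijective. The cone $\sigma$ has multiplicity $\mu$ and contains no point of $M_1$, so it contains a point of some $M_i$ with $i\geq2$. Hence $\sigma'$ contains a point of $M_i'$. Therefore $(\mu,k)$ has dropped.
\end{proof}

\section{The universal family}\label{sec-univ}
The parameter cones used here are a variant of the type cones of McMullen \cite{McM}.

\begin{dfn}
A {\em cell} is a lattice $N_P$ together with a full-dimensional polyhedron $P$ in an affine space under $N_P\otimes\R$, such that $P$ has a vertex and rational facet normals. An isomorphism of cells is an affine bijection whose linear part identifies the lattices. Faces of cells are cells. A bounded edge of a cell is a positive real multiple of a primitive vector, and this multiple is its {\em length}. A {\em configuration} is a finite set of isomorphism classes of cells which is closed under taking faces.
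\end{dfn}

Let $\cS$ be a configuration, and let $\lambda_1<\cdots<\lambda_n$ be the lengths that occur in it. Let $C=C(\cS)$ be the set of $\ell\in\R^n$ with $0\leq\ell_1\leq\cdots\leq\ell_n$ and with the following property. For each $P\in\cS$ there are points $p(\ell)\in N_P\otimes\R$, indexed by the vertices $p$ of $P$, such that
$$
p(\ell)-q(\ell)=\ell_iu\quad\text{whenever $[p,q]$ is an edge and $p-q=\lambda_iu$ with $u$ primitive.}
$$
This property amounts to rational linear equations, one system for each cycle of edges. So $C$ is a cone, with the lattice induced from $\Z^n$, and $\lambda\in C^\circ$. The graph of bounded edges of $P$ is connected, so the points $p(\ell)$ are unique once one of them is put at the origin.

Let $P(\ell)$ be the sum of the convex hull of the $p(\ell)$ and the recession cone of $P$. Put
$$
E_P=\{(\ell,x)\mid\ell\in C,\ x\in P(\ell)\},\qquad N_{E_P}=N_C\oplus N_P.
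$$
A different choice of origin changes $E_P$ by an integral shear over $C$.

\begin{lem}\label{lem-type}
$(1)$ The faces of $P(\ell)$ are the $Q(\ell)$, where $Q$ runs over the faces of $P$. In particular $\cS(\ell)=\{P(\ell)\mid P\in\cS\}$ is a configuration.

$(2)$ $E_P$ is a cone. Its faces are the restrictions of the $E_Q$ to the faces of $C$.

$(3)$ Let $C_1$ be a face of $C$, and $\ell'\in C_1^\circ$. Deleting zero and repeated coordinates identifies $C_1$ with $C(\cS(\ell'))$, and identifies the restriction of $E_P$ to $C_1$ with $E_{P(\ell')}$.
\end{lem}

\begin{proof}
The normal fan $\Sigma$ of $P$ has convex support. Its maximal cones correspond to the vertices of $P$, and its interior walls to the bounded edges. The linear forms given by the points $p(\ell)$ glue to a continuous function $h_\ell$ on $\Sigma$. It bends by $\ell_i\geq0$ across each wall dual to an edge of length $\lambda_i$. Hence $h_\ell$ is convex, and it is the support function of $P(\ell)$.

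Since $h_\ell$ is linear in $\ell$, we have $P(\ell_1+\ell_2)=P(\ell_1)+P(\ell_2)$ for $\ell_1,\ell_2\in C$. So $E_P$ is the cone generated by the graphs of the vertices and the recession cone. A linear form which is maximal on $P$ along $Q$ is maximal on $P(\ell)$ along $Q(\ell)$, and its maximum is linear in $\ell$. This gives (1) and (2).

The domains of linearity of $h_{\ell'}$ are obtained from $\Sigma$ by erasing the walls with $\ell_i'=0$. A function on $\Sigma$ is linear on these domains exactly when it does not bend across the erased walls. Each remaining wall lies in the wall dual to an edge of $P(\ell')$ of length $\ell'_i$. So the lengths of $\cS(\ell')$ are the nonzero values among the $\ell_i'$. The points of $C(\cS(\ell'))$ thus correspond to the $\ell\in C$ satisfying every equality among $0,\ell_1,\ldots,\ell_n$ that holds at $\ell'$, and they give the same polyhedra. These equalities cut out $C_1$, which proves (3).
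\end{proof}

Let $|\fB|$ be the set of all configurations. Let $|\fX|$ be the set of isomorphism classes of triples $(\cS,P,x)$ with $P\in\cS$ and $x\in P^\circ$. There are maps
$$
C(\cS)\to|\fB|,\quad\ell\mapsto\cS(\ell),\qquad\qquad E_P\to|\fX|,\quad(\ell,x)\mapsto(\cS(\ell),F,x),
$$
where $F$ is the face of $P(\ell)$ with $x\in F^\circ$. By Lemma \ref{lem-type}, they restrict on each face to a map of the same kind. The first map is injective on $C(\cS)^\circ$, because $\ell$ is then the list of lengths of $\cS(\ell)$. For $\ell\in C(\cS)^\circ$, an isomorphism $P(\ell)\to Q(\ell)$ preserves the lengths of edges, so it extends to an isomorphism $E_P\to E_Q$ over $C(\cS)$.

It follows that points of these cones are identified only through isomorphisms between their faces. Take the barycenter of a cone to be the sum of its generators. An isomorphism between faces preserves barycenters and dimensions. So it never identifies two distinct points of one cone of a barycentric subdivision (cf.\ \cite[\S2.6]{ACP}).

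Give $|\fB|$ the images of the barycentric cones of the $C(\cS)$. Give $|\fX|$ the images of the intersections of barycentric cones of $E_P$ with preimages of barycentric cones of $C(\cS)$. We obtain a map
$$
\fX\longrightarrow\fB
$$
which satisfies the definition of a map of complexes, except for finiteness. The cones $C(\cS)$ and $E_P$ depend only on the normal fans and on the index $i$ attached to each edge. Hence $\fB$ is a union of finite subcomplexes $\fB_1\subset\fB_2\subset\cdots$, and the preimage of each $\fB_k$ is finite.

By Theorem \ref{thm-ext}, we can choose semistable reductions over $\fB_1,\fB_2,\ldots$ in turn, each extending the previous one. We fix such a choice once and for all, and call the union
$$
\fX'\longrightarrow\fB'.
$$
It induces an alteration $C(\cS)'$ of each $C(\cS)$. It also induces a subdivision $E_P'$ of each $E_P\times_{C(\cS)}C(\cS)'$, semistable over $C(\cS)'$. By construction these are compatible with isomorphisms of cells, with faces of cells, and with the identifications of Lemma \ref{lem-type} (3).

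\begin{dfn}
A {\em family} over a cone $\tau$ is a finite set $\cF$ of isomorphism classes of surjective saturated maps $\sigma\to\tau$, which contains with $\sigma$ every face of $\sigma$ that maps onto $\tau$. Its {\em pullback} along a map of cones $\tau_1\to\tau$ is $\{\sigma\times_\tau\tau_1\mid\sigma\in\cF\}$.
\end{dfn}

\begin{prop}\label{prop-family}
$(1)$ The pullback of a family is a family. If $\tau_1$ is a face of $\tau$, the pullback consists of all faces of members of $\cF$ that map onto $\tau_1$.

$(2)$ To each family $\cF$ over $\tau$ one can attach an alteration $\tau'$ of $\tau$ and, for each $\sigma\in\cF$, a subdivision $\sigma'$ of $\sigma\times_\tau\tau'$ which is polystable over $\tau'$. These data are compatible with isomorphisms, with passing to faces of $\sigma$ in $\cF$, and with pullback along every map of cones $\tau_1\to\tau$. They are trivial if all members of $\cF$ are isomorphic to $\tau$.
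\end{prop}

\begin{proof}
For $w\in\tau$, the fiber $\sigma_w$ is a cell, with the lattice induced from $\ker(N_\sigma\to N_\tau)$. A face of $\sigma$ that meets one fiber over $\tau^\circ$ maps onto $\tau$. So the faces of $\sigma_w$, for all $w\in\tau^\circ$, correspond to the faces of $\sigma$ that map onto $\tau$. Since $\sigma\to\tau$ is saturated, a vertex corresponds to a face mapping isomorphically to $\tau$, that is, to an integral linear section. The length of a bounded edge $e$ is therefore an integral linear form $\ell_e$ on $\tau$, positive on $\tau^\circ$.

Subdivide $\tau$ by all hyperplanes $\ell_e=\ell_{e'}$, where $e$ and $e'$ run over the edges of all members of $\cF$. Let $\kappa$ be a maximal cone of this subdivision, and let $w\in\kappa^\circ$. The fibers over $w$ form a configuration $\cS_w$. Listing the distinct forms $\ell_e$ in increasing order gives a map of cones
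$$
\chi\colon\kappa\longrightarrow C(\cS_w).
$$
For $P=\sigma_w$ we have
$$
\sigma\times_\tau\kappa\ \cong\ E_P\times_{C(\cS_w)}\kappa.\eqno{(\ast\ast)}
$$
Indeed, take one vertex section as the origin. This identifies the two lattices. The fibers over $\kappa^\circ$ then have the same vertices and the same recession cone, and each side is the closure of its part over $\kappa^\circ$.

By $(\ast\ast)$ and Lemma \ref{lem-type} (1), every face of every fiber of $\sigma$ is a fiber of a face of $\sigma$ that maps onto $\tau$. Saturated maps are stable under base change, so (1) follows.

Over $\kappa$, define $\tau'$ and $\sigma'$ as the pullbacks of $C(\cS_w)'$ and $E_P'$. Each cone of $\sigma'$ is a base change of a semistable cone, so $\sigma'\to\tau'$ is polystable. Let $\kappa_0$ be a face of $\kappa$, and $w_0\in\kappa_0^\circ$. By Lemma \ref{lem-type} (3), the restrictions of $\chi$ and $(\ast\ast)$ to $\kappa_0$ are the corresponding maps for the configuration $\cS_{w_0}$. They do not depend on $\kappa$, so the pullbacks glue. Compatibility with isomorphisms and faces is inherited from the $E_P'$.

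Now let $g\colon\tau_1\to\tau$ be any map of cones. The length forms of the pullback family are those $\ell_e\circ g$ which are not identically zero. An equation between a zero form and a nonnegative form subdivides nothing. So the subdivision of $\tau_1$ by hyperplanes is the pullback of that of $\tau$. If one of its cones $\kappa_1$ maps into $\kappa$, then $\chi\circ g$ maps $\kappa_1^\circ$ into the relative interior of a face of $C(\cS_w)$. Lemma \ref{lem-type} (3) identifies $\chi\circ g$ with the map $\chi$ of the pullback family, and likewise for $(\ast\ast)$. This proves compatibility with pullback.

If all members of $\cF$ are isomorphic to $\tau$, then $C(\cS_w)$ and $E_P$ are zero, and nothing is changed.
\end{proof}

\section{Log alterations}\label{sec-log}
For a geometric point $s$ of an fs log scheme $S$, let $\tau_s=\Hom(\ovl{\M}_{S,s},\R_{\geq0})$, with lattice $\Hom(\ovl{\M}{}^{\gp}_{S,s},\Z)$. A {\em chart neighborhood} of $s$ is an \'etale neighborhood $V$ with a chart $\ovl{\M}_{S,s}\to\M_V$ inducing the identity at $s$. The chart identifies $\tau_{s'}$ with a face of $\tau_s$, for every geometric point $s'$ of $V$.

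\begin{dfn}\label{dfn-alt}
A {\em system of alterations} on $S$ consists of an alteration $\tau'_s$ of each $\tau_s$, such that each $s$ has a chart neighborhood on which every $\tau'_{s'}$ is the restriction of $\tau'_s$. The associated {\em log alteration} $S'\to S$ is the following subfunctor of $S$ on fs log schemes. A morphism $T\to S$ lies in $S'$ if, for every geometric point $t$ of $T$ with image $s$, the map $\tau_t\to\tau_s$ factors through a cone of $\tau'_s$, lattice included. It is a {\em log modification} if no lattice is changed.
\end{dfn}

Over a chart neighborhood, $S'$ is the pullback of the toric stack defined by $\tau'_s$. So $S'$ is an algebraic stack with an fs log structure, proper and log \'etale over $S$. A log modification is representable. The cones of $S'$ over $s$ are the cones of $\tau'_s$ that meet $\tau_s^\circ$. See \cite[\S9]{KK}, \cite{AW} and \cite{Mol}. The formation of $S'$ commutes with base change by definition. We call $S'\to S$ {\em projective} if it comes from a projective alteration of a complex associated with $S$.

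For a morphism $X\to B$ and a geometric point $x$ over $b$, we write $\sigma_x\to\tau_b$ for the map of cones. A log smooth morphism is polystable, or semistable, in the sense of the introduction exactly when its cones are so. This follows from the chart criterion \cite[IV.3.3.1]{Og}.

Suppose that $X\to B$ is saturated. For each face of $\sigma_x$, the corresponding local homomorphism of sharp monoids is exact, and is injective on groups with torsion-free cokernel \cite{Ts}, \cite[I.4]{Og}. Dually, $\sigma_x\to\tau_b$ is surjective and saturated. Let $\cF_b$ be the set of isomorphism classes of the maps $\sigma_x\to\tau_b$, for all $x$ over $b$.

\begin{lem}\label{lem-const}
Let $f\colon X\to B$ be proper, log smooth and saturated.

$(1)$ Each $\cF_b$ is a family. Each $b$ has a chart neighborhood $V$ such that $\cF_{b'}$ is the pullback of $\cF_b$ to the face $\tau_{b'}$, for all geometric points $b'$ of $V$.

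$(2)$ If $T\to B$ maps $t$ to $b$, then the family of $X\times_BT$ at $t$ is the pullback of $\cF_b$ along $\tau_t\to\tau_b$.
\end{lem}

\begin{proof}
(1) Let $V$ be a chart neighborhood of $b$, and let $x$ lie over $b$. Put $Q=\ovl{\M}_{B,b}$ and $P=\ovl{\M}_{X,x}$. The group $P^{\gp}/Q^{\gp}$ is torsion-free. By \cite[IV.3.3.1]{Og}, $x$ has a chart neighborhood $W$ with a strict smooth morphism
$$
W\longrightarrow V_P:=V\times_{\A_Q}\A_P.
$$
The torus $H=\Hom(P^{\gp}/Q^{\gp},\mathbb{G}_m)$ acts on $V_P$ over $V$ and preserves the cones of its points. Exactness gives $P\cap Q^{\gp}=Q$, so $V_P\to V$ is a good quotient by $H$.

The $H$-translates of the image of $W$ form an $H$-stable open set. It contains the image of $x$, which is an $H$-fixed point, and hence is the unique closed orbit in the fiber over $b$. So its complement misses that fiber. The image of the complement in $V$ is closed. After shrinking $V$, the translates therefore cover $V_P$.

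Let $\sigma_0$ be a face of $\sigma_x$ mapping onto $\tau_{b'}$. The toric stratum of $\A_P$ for $\sigma_0$ surjects onto the stratum of $\A_Q$ for $\tau_{b'}$. So $V_P$ has a point over $b'$ with cone $\sigma_0$, and hence so does $W$. Conversely, the cone of any point of $W$ over $b'$ is a face of $\sigma_x$ mapping onto $\tau_{b'}$.

Finitely many such $W$ cover the fiber over $b$. Since $f$ is proper, they cover $X\times_BV$ after $V$ is shrunk. Thus $\cF_{b'}$ consists of the faces of finitely many $\sigma_x$ that map onto $\tau_{b'}$. Taking $b'=b$ shows that $\cF_b$ is a family. The second assertion follows from Proposition \ref{prop-family} (1).

(2) Since $f$ is saturated, the underlying scheme of $X\times_BT$ is the ordinary fiber product. Its cone at a point over $(x,t)$ is $\sigma_x\times_{\tau_b}\tau_t$.
\end{proof}

\section{Proof of the theorems}\label{sec-proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm-main}}]
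Apply Proposition \ref{prop-family} to each family $\cF_b$. We get an alteration $\tau_b'$ of $\tau_b$. For each $x$ over $b$ we also get a subdivision $\sigma_x'$ of $\sigma_x\times_{\tau_b}\tau_b'$, which is in particular an alteration of $\sigma_x$.

By Lemma \ref{lem-const} (1) and compatibility with pullback to faces of $\tau_b$, the $\tau_b'$ form a system of alterations on $B$. By the same facts and compatibility with faces of $\sigma_x$, the $\sigma_x'$ form a system of alterations on $X$. Let $B'$ and $X'$ be the associated log alterations. Then $X'\to X\times_BB'$ is a log modification, so $X'\to B'$ is log smooth. It is polystable because its cones are.

Property (a) follows from Lemma \ref{lem-const} (2) and compatibility with arbitrary pullbacks. In (b), the morphisms $Y\to B$ and $X\to B$ have the same families $\cF_b$, and $Y\to X$ induces isomorphisms on cones. Property (c) is the last assertion of Proposition \ref{prop-family}.
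\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{cor-local}}]
Fix once and for all a total order on the lattice points of $\fX'$. It orders the rays of $\fX'$ through their generators. Let $\tau_b''$ be the barycentric subdivision of $\tau_b'$, each cone being given the lattice spanned by the barycenters on its rays. It is regular. Label each generator by the dimension of the cone whose barycenter it is. These labels order the rays of each cone.

Each cone of $\sigma_x'\times_{\tau_b'}\tau_b''$ is canonically of the form $\xi\times_\beta\rho$. Here $\rho\in\tau_b''$, and $\xi\in\fX'$ and $\beta\in\fB'$ are the smallest cones containing its images. Subdivide it by Lemma \ref{lem-dice}. The rays of the result are generated by pairs $(y,u)$, where $y$ is a lattice point of $\xi$, and $u$ is a generator of $\rho$ or $0$. Give $u=0$ the label $0$. Order these pairs first by the label of $u$ and then by $y$, and take the pulling triangulation.

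Since $\xi$ is regular, the result is semistable by Lemma \ref{lem-dice} (2). Every operation used is compatible with isomorphisms and with passing to faces. So we obtain systems of alterations on $B$ and on $X$. They depend only on the cones and on the families $\cF_b$. A strict base change preserves these, and so does a morphism as in (b).
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm-strong}}]
By \cite[\S10]{KK}, the strata of $X$ and $B$ give complexes $\Sigma(X)$ and $\Sigma(B)$, with one cone for the generic point of each stratum. The morphism $f$ induces a map between them. Let $\Sigma_0\subset\Sigma(B)$ consist of the cones of the strata that meet $U$. It is a subcomplex because $U$ is open.

Each stratum of $X$ is flat over the stratum of $B$ that contains its image. Indeed, $X$ is locally smooth over $B\times_{\A_Q}\A_P$ for an injective chart $Q\to P$, and the induced maps between toric strata are flat homomorphisms of tori. So the generic point of a stratum of $X$ maps to the generic point of a stratum of $B$. If the latter stratum meets $U$, its generic point lies in $U$. Hence $\Sigma(X)\to\Sigma(B)$ is semistable over $\Sigma_0$.

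By Theorem \ref{thm-ext}, the trivial reduction over $\Sigma_0$ extends to a semistable reduction over $\Sigma(B)$. It defines systems of alterations on $B$ and $X$ which are trivial over $U$. The associated log alterations are the required $B'$ and $X'$.
\end{proof}

We end by showing that the reduction of Theorem \ref{thm-strong} cannot be made equivariant. It follows that no rule as in Theorem \ref{thm-main} leaves all semistable morphisms unchanged.

\begin{prop}\label{prop-example}
Over any field there is a proper, log smooth, saturated toric morphism $f\colon X\to\mathbb{A}^2$ of relative dimension two, with an involution $\iota$ over $\mathbb{A}^2$, having the following properties. It is semistable over the complement $U$ of one coordinate axis. There are no log alteration $B'\to\mathbb{A}^2$ and $\iota$-invariant log modification $X'\to X\times_{\mathbb{A}^2}B'$, both trivial over $U$, such that $X'\to B'$ is polystable.
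\end{prop}

\begin{proof}
For $(\alpha,\beta)\in\R_{\geq0}^2$, consider the hexagon in $\R^2$ with vertices
\begin{gather*}
o=(0,0),\qquad p=(\alpha,0),\qquad p'=(\alpha+\beta,\beta),\\
o'=(\alpha+\beta,\alpha+\beta),\qquad q'=(\beta,\alpha+\beta),\qquad q=(0,\alpha).
\end{gather*}
Cut it into two triangles and the rectangle $R=pp'q'q$. Divide its exterior by half-lines going down from $o$ and $p$, right from $p'$ and $o'$, up from $o'$ and $q'$, and left from $q$ and $o$.

As $(\alpha,\beta)$ varies, these cells sweep out a fan in $\Z^2\oplus\Z^2$ which is proper over $\R_{\geq0}^2$. It is saturated, because the vertices are integral linear functions of $(\alpha,\beta)$. Let $f$ be the associated toric morphism, and let $\iota$ exchange the two fiber coordinates. Over $(1,0)$ the decomposition consists of a unit square with one diagonal, four strips and four quadrants. So $f$ is semistable over the open set $U$ corresponding to the ray $\beta=0$.

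Suppose that $B'$ and $X'$ exist. They induce an alteration of $\R_{\geq0}^2$ and an $\iota$-invariant polystable subdivision of the cone swept out by $R$. Both are trivial over the ray $\beta=0$. Let $\rho$ be the two-dimensional cone of the base containing that ray. Over $w\in\rho^\circ$, the vertices of the subdivision of $R$ are linear functions of $w$. At $w=(1,0)$ each of them equals $p$ or $q$, since the edge $[p,q]$ is not subdivided there. So for $w$ close to $(1,0)$, no vertex lies on the fixed line of $\iota$.

A general point of that line in $R$ is then interior to a polygon $\Pi$ of the subdivision, and $\iota(\Pi)=\Pi$. By polystability, $\Pi$ is a triangle, or a parallelogram whose primitive edge directions form a basis of $\Z^2$. A triangle stable under a reflection has a vertex on the fixed line, so $\Pi$ is a parallelogram. Having no vertex on the fixed line, it has two sides perpendicular and two sides parallel to that line. But $(1,-1)$ and $(1,1)$ span a sublattice of index two, a contradiction.
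\end{proof}

\end{document}
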